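\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Infinitely generated Veech groups]{Strata and trace fields of\\ infinitely generated Veech groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in genus at least three, every connected component of every stratum of Abelian differentials contains a surface with infinitely generated Veech group and dense orbit. We also prove that every totally real number field other than~$\Q$ is the trace field of an infinitely generated Veech group.
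\end{abstract}
\maketitle

\section{Introduction}

An Abelian differential~$\omega$ turns a closed Riemann surface into a translation surface~$X$. The derivatives of its orientation-preserving affine automorphisms form a discrete subgroup~$\SL(X)$ of~$\SL_2(\R)$, the Veech group. Up to a finite kernel, this is the stabiliser of the Teichm\"uller disc of~$X$ in the mapping class group. Deciding which Fuchsian groups arise in this way, and on which surfaces, is one of the basic problems of Teichm\"uller dynamics, see the list of Hubert, Masur, Schmidt and Zorich~\cite{HMSZ}.

\subsection*{Finite generation of Veech groups}
Veech asked whether~$\SL(X)$ is always finitely generated~\cite{Ve95}. Counterexamples were found by McMullen in the stratum~$\mathcal H(1,1)$~\cite{McInf}, and by Hubert and Schmidt among branched covers of lattice surfaces~\cite{HS}. Lanneau and Nguyen later found examples among Prym eigenforms~\cite{LN}.

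To our knowledge, all previous examples share two features. Firstly, their $\GL_2^+(\R)$-orbit closures have rank one. This confines them to very special loci, and in particular none of them lies in a minimal stratum~$\mathcal H(2g-2)$. Secondly, their trace fields are quadratic. Both features come from the proofs, which need every direction in a large family to be completely periodic. In higher degree this kind of periodicity is known to break down, by work of Arnoux and Schmidt~\cite{AS} and of Boulanger~\cite{Bou}. This leaves the problem of determining the strata and the trace fields for which Veech's question has a negative answer.

\subsection*{Thurston--Veech's construction}
Two multicurves that fill a surface decompose it into rectangles. Thurston~\cite{Th} and Veech~\cite{Ve89} choose the side lengths so that both multitwists become affine. Lanneau and Liechti~\cite{LL} used this construction to obtain all trace field degrees in all components of strata. Their method is to work in a family of such surfaces whose parameters are specified only at the end, and to force Galois conjugates of the stretch factor onto the unit circle by counting eigenvalues of the intersection graph. We apply these two ideas to the problem of finite generation, which is not considered in~\cite{LL}.

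\subsection*{Main results}
Our first result shows that infinite generation imposes no restriction on the component, and does not force the orbit closure to be small.

\begin{thm}
\label{thm:strata}
Let~$K$ be a real quadratic field. Every connected component of every stratum of Abelian differentials in genus~$g\ge3$ contains a surface whose Veech group is infinitely generated with trace field~$K$, and whose $\GL_2^+(\R)$-orbit is dense in the component.
\end{thm}

This settles the problem for strata.

\begin{cor}
\label{cor:strata}
A connected component of a stratum in genus~$g\ge 2$ contains a surface with infinitely generated Veech group if and only if it is not~$\mathcal H(2)$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:strata}, only genus two remains. Examples in~$\mathcal H(1,1)$ are given in~\cite{McInf}. In~$\mathcal H(2)$, a Veech group with a hyperbolic element is a lattice~\cite{McHil}, and a Fuchsian group without hyperbolic elements is virtually cyclic. Both are finitely generated.
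\end{proof}

Our second result settles the problem for trace fields, among the groups that contain a parabolic element.

\begin{thm}
\label{thm:fields}
A number field~$K\subset\R$ is the trace field of an infinitely generated Veech group containing a parabolic element if and only if~$K$ is totally real and~$K\neq\Q$. Moreover, for every~$d\ge2$ there is such a group in genus~$2d$ whose trace field has degree~$d$.
\end{thm}

We deduce Theorem~\ref{thm:fields} from a statement about marked points. Suppose that~$\SL(Y)$ contains a hyperbolic element~$A$ and has trace field~$K\ne\Q$. We call~$A$ a \emph{Salem element} if~$\sigma(\operatorname{tr}A)\in(-2,2)$ for every embedding~$\sigma\colon K\to\mathbb C$ other than the inclusion. After a linear change of coordinates, the periods of~$Y$ span~$K^2$ over~$\Q$, see~\S\ref{sec:criterion}. A \emph{$K$-point} of~$Y$ is then a point that is joined to a zero by a path with holonomy in~$K^2$.

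\begin{thm}
\label{thm:limit}
Suppose that~$\SL(Y)$ is nonelementary and contains a Salem element. Let~$F$ be a finite set of $K$-points, and let~$\Gamma_F$ be the group of derivatives of the affine automorphisms that fix~$F$ pointwise. Then~$\Gamma_F$ and~$\SL(Y)$ have the same limit set.
\end{thm}

The surfaces in Theorem~\ref{thm:fields} are branched covers, and we do not know whether our two main results can be combined.

\begin{que}
Is there a surface with dense orbit in a component of a stratum whose Veech group is infinitely generated with trace field of degree at least three?
\end{que}

\subsection*{Branched covers of lattice surfaces}
Two well-known questions ask whether a Veech group can be generated by a single hyperbolic element, and whether its limit set can be a Cantor set, see~\cite{HMSZ}. We do not answer them in general, but Theorem~\ref{thm:limit} excludes a natural class of candidates.

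\begin{cor}
\label{cor:covers}
Let~$Y$ be a lattice surface whose Veech group contains a Salem element, and let~$X\to Y$ be a translation covering with arbitrary branch points. If~$\SL(X)$ contains a hyperbolic element, then its limit set is the whole circle.
\end{cor}

Salem elements of lattice Veech groups were studied by Avila and Delecroix~\cite{AD} in connection with weak mixing.

The method of Hubert and Schmidt requires the branch points to be so-called connection points. It applies to the centres of the double pentagon, and they asked whether the centres of the double heptagon are connection points too. Boulanger proved that they are not~\cite{Bou}. The corresponding Veech group turns out to be infinitely generated nonetheless.

\begin{cor}
\label{cor:triangle}
The unfolding of the triangle with angles~$\left(\frac{5\pi}{14},\frac{5\pi}{14},\frac{2\pi}{7}\right)$ has an infinitely generated Veech group with cubic trace field.
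\end{cor}

\subsection*{Outline of the proof of the main results}
In all cases we exhibit a periodic direction that lies in the limit set without being parabolic. This rules out finite generation, as we recall in~\S\ref{sec:criterion}. The proof of Theorem~\ref{thm:strata} in~\S\ref{sec:strata} has three steps.
\smallskip

\emph{Step 1) construct a pattern.} In each component we find a surface tiled by rectangles that has only two columns, and in which two of the rows are those of an L-shaped surface in~$\mathcal H(2)$.
\smallskip

\emph{Step 2) twist the other rows.} We impose the condition of Thurston and Veech on all the remaining rows. A horizontal shear that twists each of them an integer number of times changes only the L-shaped part. The vertical flow of the sheared surface can therefore be understood in genus two. Under one linear condition on the heights, it is always parabolic.
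\smallskip

\emph{Step 3) specify the lengths.} We choose the widths and heights in~$K$ so that the horizontal direction is not parabolic, and so that the surface avoids all proper orbit closures.
\medskip

Theorem~\ref{thm:limit} is proved in~\S\ref{sec:fields}. The powers of a Salem element increase the Galois conjugates of the coordinates of a $K$-point at most linearly. Hence many affine automorphisms send~$F$ to few places, and the pigeonhole principle produces elements of~$\Gamma_F$.

\section{A criterion for infinite generation}
\label{sec:criterion}

All translation surfaces in this paper are closed and of genus at least two. We write~$\Sigma$ for the set of zeros and regard limit sets as subsets of the circle of directions~$\mathbb P^1(\R)$. The modulus of a cylinder is its height divided by its circumference. A direction is \emph{parabolic} if it is fixed by a parabolic element of the Veech group. We use two standard facts.

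\begin{enumerate}
\item[(F1)] A direction is parabolic if and only if the surface decomposes into cylinders in this direction with commensurable moduli. In this case there is an affine multitwist fixing the saddle connections in this direction pointwise~\cite{Ve89}.
\item[(F2)] If~$A\in\SL(X)$ is hyperbolic, then the trace field is~$K=\Q(\operatorname{tr}A)$. The absolute and the relative periods span the same $\Q$-subspace of~$\R^2$, and this is a $K$-vector space of dimension two~\cite[Appendix]{KS}, \cite[\S9]{McInf}.
\end{enumerate}

In the situation of~(F2), we can choose linear coordinates in which the periods span~$K^2$. Then~$\SL(X)\subset\SL_2(K)$.

The following criterion is a local form of the argument used in~\cite{McInf,HS}.

\begin{lem}
\label{lem:criterion}
If the direction of a saddle connection of~$X$ lies in the limit set of~$\SL(X)$ and is not parabolic, then~$\SL(X)$ is infinitely generated.
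\end{lem}

\begin{proof}
We may assume that the holonomy~$v$ of the saddle connection is horizontal. Every limit point of a finitely generated Fuchsian group is parabolic or conical~\cite[\S10.2]{Bea}. If the horizontal direction is conical, there are~$t_n\to\infty$ and~$A_n\in\SL(X)$ such that the matrices~$A_n\operatorname{diag}(e^{t_n},e^{-t_n})$ are bounded. Then~$A_nv\to0$. This is impossible, since each~$A_nv$ is the holonomy of a saddle connection of~$X$.
\end{proof}

\section{Strata of Abelian differentials}
\label{sec:strata}

In this section we prove Theorem~\ref{thm:strata}. We fix a real quadratic field~$K$ and write~$x\mapsto x'$ for Galois conjugation, both on~$K$ and on cohomology with coefficients in~$K$.

\subsection{Constructing a surface}

\begin{lem}
\label{lem:pattern}
Every connected component of every stratum in genus~$g\ge2$ contains a surface with the following properties.
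\begin{enumerate}
\item It decomposes into exactly two maximal vertical cylinders~$V_1$ and~$V_2$.
\item It has regular closed horizontal geodesics~$\alpha_1$ and~$\alpha_2$, where~$\alpha_1$ crosses~$V_1$ once and misses~$V_2$, and~$\alpha_2$ crosses each of~$V_1$ and~$V_2$ once.
\end{enumerate}
\end{lem}

\begin{proof}
Every component contains a surface made of a single horizontal cylinder~\cite{Zo}. Each horizontal saddle connection appears once on its top and once on its bottom. The two cyclic orders are different, since otherwise all cone angles would be~$2\pi$. Hence there are saddle connections~$e,f,\tau$ that appear, from left to right, in the cyclic order~$(e,\tau,f)$ on the top and~$(e,f,\tau)$ on the bottom.

Unroll the cylinder to a periodic strip in the plane. Make the strip very tall, and twist it so that a top copy of~$e$ lies vertically above a bottom copy. Now rotate all boundary segments other than the copies of~$e$ and~$f$ simultaneously, through an angle that increases from~$0$ to~$\pi/2$. We keep the two chosen copies of~$e$ in place. At every moment the top and the bottom are embedded broken lines with a common period, whose horizontal component is at least~$|e|+|f|$. They stay disjoint if the strip is tall enough. Dividing by the period and gluing, we get a path in the stratum.

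At the end of this path both broken lines are staircases. The rectangle between the two copies of~$f$ closes up to a vertical cylinder~$V_1$, and the one between the two copies of~$e$ to a vertical cylinder~$V_2$. These cylinders cover the surface and have zeros on all their boundary circles, which gives~(1). The top copy of~$\tau$ lies on the left side of~$V_1$, and the bottom copy lies on its right side.

The surface is connected and the two sides of~$V_1$ have equal length. So there is a vertical saddle connection~$\tau_1$ with~$V_1$ on its left and~$V_2$ on its right, and another one,~$\tau_2$, with~$V_2$ on its left and~$V_1$ on its right. We may add the same amount to the lengths of~$\tau_1$ and~$\tau_2$, and we may twist~$V_1$ and~$V_2$, without leaving the component. Lengthen~$\tau_1$ and~$\tau_2$ until each takes up more than half of its side of~$V_1$. Twist~$V_1$ so that a horizontal segment across~$V_1$ joins the midpoint of~$\tau$ to itself. This is~$\alpha_1$. By our choice of lengths, some horizontal segment across~$V_1$ joins an interior point of~$\tau_2$ to an interior point of~$\tau_1$. Twist~$V_2$ so that these two points are also joined by a horizontal segment across~$V_2$. The union of the two segments is~$\alpha_2$.
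\end{proof}

\subsection{Calculating the flux}
\label{sec:flux}
Suppose that the horizontal and the vertical direction of a surface are both completely periodic. The saddle connections in these directions cut it into rectangles. We call the maximal horizontal cylinders \emph{rows} and the maximal vertical cylinders \emph{columns}. Let the $i$-th row have core curve~$\alpha_i$, height~$h_i$, circumference~$w_i$ and modulus~$m_i=h_i/w_i$. Let the $j$-th column have core curve~$\beta_j$ and width~$u_j$. The numbers~$h_i>0$ and~$u_j>0$ can be varied freely without changing the pattern of rectangles, and~$w_i=\sum_j i(\alpha_i,\beta_j)u_j$.

Let~$\alpha_i^*\in H^1(X,\Sigma;\Z)$ count upward crossings of~$\alpha_i$, and let~$\beta_j^*$ count crossings of~$\beta_j$ from left to right. Then
\[
a=[\operatorname{Re}\omega]=\sum_j u_j\beta_j^*,\qquad b=[\operatorname{Im}\omega]=\sum_i h_i\alpha_i^*.
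\]
We write~$\langle x,y\rangle=\int x\wedge y$ for the cup product of the underlying absolute classes. With~$\alpha_i$ oriented to the right and~$\beta_j$ upwards, we have~$\langle x,\alpha_i^*\rangle=x(\alpha_i)$ and~$\langle\beta_j^*,x\rangle=x(\beta_j)$.

Assume that all~$h_i$ and~$u_j$ lie in~$K$, and set
\[
\theta(X)=\sum_i h_iw_i'=\sum_i m_i\,w_iw_i'.
\]
Then~$\langle a,a'\rangle=\langle b,b'\rangle=0$ and~$\langle a',b\rangle=\theta(X)$. For~$s\in\Z$, let~$X_s$ be the image of~$X$ under~$\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. The real and imaginary parts of its differential have classes~$a_s=a+sb$ and~$b$, so
\begin{equation}
\label{eq:flux}
\langle a_s,a_s'\rangle=s\left(\theta(X)'-\theta(X)\right),\qquad \langle a_s,b'\rangle=\theta(X)'.
\end{equation}

Up to sign, the first of these numbers is McMullen's Galois flux of the vertical foliation. The next lemma is due to him~\cite{McInf}, see also Calta~\cite{Ca}. We include a proof of the exact form that we need.

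\begin{lem}
\label{lem:periodic}
Let~$Y\in\mathcal H(2)$, and suppose that~$a=[\operatorname{Re}\omega]$ lies in~$H^1(Y;K)$ and satisfies~$\langle a,a'\rangle=0$. Then~$Y$ decomposes into at most two vertical cylinders.
\end{lem}

\begin{proof}
The vertical saddle connections cut~$Y$ into cylinders and minimal components. Represent~$a'$ by a smooth closed form~$\eta$ vanishing near the zero. For each piece~$M$, set~$\phi(M)=\int_M\operatorname{Re}\omega\wedge\eta$. These numbers add up to~$\langle a,a'\rangle=0$. If~$M$ is a cylinder with core~$\beta$, then~$\phi(M)$ is a multiple of~$a(\beta)'=0$.

We claim that~$\phi(M)\neq0$ if~$M$ is minimal. Choose a horizontal segment~$I\subset M$ whose endpoints have horizontal coordinates in~$K$, measured from the zero. The first return map to~$I$ is a minimal interval exchange whose lengths span a $\Q$-vector space of dimension two. Such a map is uniquely ergodic by a theorem of Boshernitzan~\cite{Bos}. Follow a typical vertical trajectory from~$I$ until its $n$-th return, and close it up along~$I$ to a loop~$\delta_n$. The numbers~$a(\delta_n)$ are bounded and pairwise distinct. If~$\phi(M)=0$, the ergodic theorem gives~$a(\delta_n)'=o(n)$. So the points~$(a(\delta_j),a(\delta_j)')$ with~$j\le n$ are~$n$ distinct points of a fixed lattice in~$\R^2$, and they lie in a box of size~$O(1)\times o(n)$. This is absurd, and the claim follows.

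Thus, if there is a minimal component, there are at least two. Each has positive genus, so curves in their interiors span~$H_1(Y;\R)$. A vertical saddle connection is disjoint from these curves. It is a closed loop because there is only one zero, and so it is null-homologous. This contradicts the fact that its holonomy is nonzero. Hence all pieces are cylinders, and a surface in~$\mathcal H(2)$ has at most two maximal cylinders in any direction.
\end{proof}

\subsection{Finding parabolic directions}

\begin{prop}
\label{prop:rows}
Let~$X$ be tiled by rectangles with side lengths in~$K$, with two columns and~$n\ge3$ rows. Assume the following.
\begin{enumerate}
\item The first row consists of one rectangle, which lies in the first column. The second row consists of two rectangles, one in each column.
\item We have~$m_2\notin\Q$, and~$m_i\in\Q$ for all~$i\ge3$.
\item We have~$\theta(X)=0$.
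\end{enumerate}
Then~$\SL(X)$ is infinitely generated and has trace field~$K$.
\end{prop}

\begin{proof}
Delete all rectangles in the rows~$i\ge3$, and close up each column by gluing its remaining rectangles in their cyclic order. By~(1), the result is an L-shaped surface~$Y\in\mathcal H(2)$ made of three rectangles. All their corners are identified to the zero of~$Y$. By~(2) and~(3),
\[
\theta(Y)=-\sum_{i\ge3}m_i\,w_iw_i'\in\Q.
\]
By~\eqref{eq:flux} and Lemma~\ref{lem:periodic}, the surface~$Y_s$ decomposes into at most two vertical cylinders for every~$s\in\Z$.

Let~$q$ be a common denominator of~$m_3,\dots,m_n$, and let~$s\in q\Z$. On each row~$i\ge3$, the shear moves the top by a multiple of the circumference relative to the bottom. So~$X_s$ is obtained from~$X$ by shearing only the three rectangles in the first two rows, keeping all other rectangles and all gluings. Consider a vertical trajectory of~$X_s$ that leaves one of the three parallelograms through an interior point of its top side. It runs through a stack of unsheared rectangles in one column, possibly empty, and meets no corner. It then enters a parallelogram at the same point as it would in~$Y_s$.

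Regular trajectories of~$Y_s$ avoid the corners of the parallelograms. Hence each vertical cylinder of~$Y_s$ extends to a vertical cylinder of~$X_s$ of the same width. Both columns of~$X$ meet the second row, so every unsheared rectangle belongs to one of the stacks above. It follows that~$X_s$ also decomposes into at most two vertical cylinders.

Let these cylinders have widths~$v_k$ and circumferences~$c_k$. The~$c_k$ are values of~$b$ on closed curves, so they lie in~$K$. By~\eqref{eq:flux} and~(3),
\[
0=\langle a_s,b'\rangle=\sum_k v_kc_k'=\sum_k\frac{v_k}{c_k}\,c_kc_k'.
\]
The norms~$c_kc_k'$ are nonzero rational numbers. So there are exactly two cylinders and their moduli are commensurable, just as in genus two~\cite{McInf,Ca}. By~(F1), the direction~$(-s,1)$ is parabolic on~$X$ for every~$s\in q\Z$.

These directions converge to the horizontal direction, which therefore lies in the limit set. It is not parabolic, as~$m_2/m_3\notin\Q$. By Lemma~\ref{lem:criterion}, the group~$\SL(X)$ is infinitely generated. In particular, it contains a hyperbolic element. The $\Q$-span of the periods lies in~$K^2$, so by~(F2) the trace field is contained in~$K$. If it were~$\Q$, all the~$w_i$ would be commensurable and so would all the~$h_i$, contradicting~(2).
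\end{proof}

\begin{remark}
Here is an example in~$\mathcal H(4)$. Take five rectangles, with right neighbours given by the permutation~$(1)(2\,3)(4\,5)$ and upper neighbours by~$(1\,2)(3\,4\,5)$. Give the columns widths~$1,\sqrt2$ and the rows heights~$8+\sqrt2$, $2+\sqrt2$, $2\sqrt2$. The moduli of the rows are~$8+\sqrt2,\sqrt2,1$, and the norms of their circumferences are~$1,-1,-8$. So Proposition~\ref{prop:rows} applies. For instance, the vertical cylinders of~$X_1$ have widths~$2-\sqrt2$, $\sqrt2-1$ and circumferences~$12+7\sqrt2$, $14+12\sqrt2$. The ratio of their moduli is~$2$.
\end{remark}

\subsection{Main result for strata}
By Eskin, Mirzakhani and Mohammadi~\cite{EMM}, every $\GL_2^+(\R)$-orbit closure is an affine invariant submanifold. In period coordinates, it is locally a finite union of subspaces~$T\otimes\mathbb C$ with~$T\subset H^1(X,\Sigma;\R)$. It has \emph{rank one} if the image of~$T$ in absolute cohomology is the plane spanned by~$a$ and~$b$. Eskin, Filip and Wright proved that in each stratum, all but finitely many affine invariant submanifolds have rank one~\cite[Theorem~1.5]{EFW}.

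\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Let~$\mathcal C$ be a component in genus~$g\ge3$. We work in period coordinates~$(a,b)$ near the surface of Lemma~\ref{lem:pattern}. Let~$\beta_j$ be the core of~$V_j$, and consider the subspaces
\[
U_1=\R\beta_1^*+\R\beta_2^*,\qquad U_2=\{x: x(\alpha_1)=x(\alpha_2)=0\}
\]
of~$H^1(X,\Sigma;\R)$. Our surface lies in~$U_1\times U_2$. On nearby surfaces in~$U_1\times U_2$, the vertical saddle connections stay vertical and the cylinders around~$\alpha_1,\alpha_2$ stay horizontal. So both properties in Lemma~\ref{lem:pattern} persist.

The matrix~$(\beta_j^*(\alpha_i))$ is invertible, so~$U_1\oplus U_2=H^1(X,\Sigma;\R)$. Hence, for a proper subspace~$T$, the space~$T\otimes\mathbb C$ meets~$U_1\times U_2$ in a proper subspace. Moreover, the image of~$U_2$ in absolute cohomology has dimension~$2g-2>2$. Removing finitely many proper subspaces, we find a nonempty open set~$W\subset U_1\times U_2$ of surfaces as in Lemma~\ref{lem:pattern} such that
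\begin{enumerate}
\item[(a)] every proper affine invariant submanifold of~$\mathcal C$ that meets~$W$ has rank one;
\item[(b)] on~$W$, the absolute class of~$b$ is not in the span of~$\alpha_1^*$ and~$\alpha_2^*$.
\end{enumerate}

Choose a surface in~$W$ for which~$b$ is rational. Its horizontal direction is completely periodic, so it is tiled by rectangles as in~\S\ref{sec:flux}. The rows with cores~$\alpha_1$ and~$\alpha_2$ satisfy~(1) of Proposition~\ref{prop:rows}, and~$n\ge3$ by~(b). Let~$\bar u_j$ and~$\bar h_i$ be its widths and heights, and let~$\bar c_1,\bar c_2$ be the circumferences of its columns. Small changes of the widths and heights keep the surface in~$W$.

We now specify the lengths. The map~$x\mapsto(x,x')$ has dense image in~$\R^2$, so we can choose~$u_1,u_2\in K$ with
\[
(u_1,u_2,u_1',u_2')\ \text{ close to }\ (\bar u_1,\bar u_2,\bar c_2,-\bar c_1).
\]
Then~$\sum_i\bar h_iw_i'=\bar c_1u_1'+\bar c_2u_2'$ is close to zero. Next, choose~$h_2\in K\setminus\Q w_2$ close to~$\bar h_2$, and~$h_i\in\Q w_i$ close to~$\bar h_i$ for~$i\ge3$. Finally, define~$h_1\in K$ by the equation~$\sum_ih_iw_i'=0$. Since~$w_1'=u_1'$ is close to~$\bar c_2\ne0$, the number~$h_1$ is close to~$\bar h_1$. We obtain a surface~$X\in W$ to which Proposition~\ref{prop:rows} applies.

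By~(a), it remains to show that the orbit closure~$\mathcal M$ of~$X$ does not have rank one. We use a standard twisting argument, compare~\cite[\S3]{Wr}. Twisting the $i$-th row by~$t_i$ turns adds~$\sum_it_iw_i\alpha_i^*$ to~$a$, and the horocycle orbit of~$X$ is the line with direction~$m=(m_i)$ in the torus~$\R^n/\Z^n$ of twists. The closure of this line is tangent to the smallest rational subspace containing~$m$, and this subspace contains~$m'$. Therefore
\[
\xi=(m_1-m_1')w_1\alpha_1^*+(m_2-m_2')w_2\alpha_2^*
\]
is tangent to~$\mathcal M$. Its absolute class is nonzero, because~$\xi(\beta_2)=(m_2-m_2')w_2\neq0$. If~$\mathcal M$ had rank one, this class would be a combination of~$a$ and~$b$. As~$\langle\xi,b\rangle=0$ and~$\langle a,b\rangle\ne0$, it would be a nonzero multiple of~$b$. This contradicts~(b), so~$\mathcal M=\mathcal C$.
\end{proof}

\section{Trace fields of higher degree}
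\label{sec:fields}

The argument of~\S\ref{sec:strata} depends on the field being quadratic. In this section we prove Theorem~\ref{thm:limit}, which works in any degree, and then derive its consequences.

\subsection{Stabilisers of marked points}
We measure a $K$-point by the Galois conjugates of its coordinates. This device is familiar from Schmidt's work on $\beta$-expansions~\cite{Sch}, and it also underlies Lemma~\ref{lem:periodic}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
It suffices to show that the repelling fixed point~$\zeta$ of every Salem element~$A$ lies in the limit set of~$\Gamma_F$. Indeed, conjugates of Salem elements are Salem elements, and the $\SL(Y)$-orbit of~$\zeta$ is dense in the limit set of~$\SL(Y)$.

Choose a hyperbolic~$B\in\SL(Y)$ that shares no fixed point with~$A$. After passing to powers,~$A$ and~$B$ freely generate a Schottky group~$G$. Choosing affine automorphisms with derivatives~$A$ and~$B$, we let~$G$ act on~$Y$. Let~$d=[K:\Q]$, and let~$\sigma$ range over the~$d-1$ embeddings of~$K$ other than the inclusion. They are real, since~$K=\Q(\operatorname{tr}A)$. Each matrix~$\sigma(A)$ is elliptic, so its powers are bounded.

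Let~$L\subset K^2$ be the group of relative periods. It is finitely generated and $G$-invariant. For~$N\geq1$, let~$Y_N$ be the $G$-invariant set of points joined to~$\Sigma$ by a path with holonomy in~$\frac1NL$. Fix~$N$ with~$F\subset Y_N$. For~$P\in Y_N$, choose a shortest segment from~$\Sigma$ to~$P$, let~$c(P)\in\frac1NL$ be its holonomy, and define the \emph{size}
\[
H(P)=\max_\sigma|\sigma(c(P))|.
\]
The vectors~$c(P)$ are bounded in~$\R^2$, and each of them comes from a bounded number of points. The~$d$ embeddings of~$K$ map~$\frac1NL$ to a lattice in~$(\R^2)^d$. Hence
\begin{equation}
\label{eq:count}
\#\{P\in Y_N:H(P)\le R\}=O\bigl(R^{2(d-1)}\bigr)\qquad(R\ge1).
\end{equation}

The difference~$c(A\cdot P)-Ac(P)$ is the holonomy of a path of bounded length with endpoints in~$\Sigma$. Such paths fall into finitely many homotopy classes, so this difference lies in a finite set~$E$ independent of~$P$. The same holds for~$B$. By induction,~$c(A^n\cdot P)=A^nc(P)+\sum_{j<n}A^je_j$ with~$e_j\in E$. Since the powers of each~$\sigma(A)$ are bounded, there is a constant~$C$ with
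\begin{equation}
\label{eq:growth}
H(A^n\cdot P)\le C(H(P)+n),\qquad H(B\cdot P)\le C(H(P)+1)
\end{equation}
for all~$P\in Y_N$ and~$n\ge1$.

Regard~$F$ as an ordered tuple, and set~$D=2(d-1)|F|$ and~$r=2D+1$. For large~$n$, apply the~$n^r$ distinct elements
\[
BA^{n_r}\cdots BA^{n_2}BA^{n_1},\qquad 1\le n_1,\dots,n_r\le n,
\]
to the tuple~$A^{n^2}\cdot F$. As~$r$ is fixed,~\eqref{eq:growth} shows that all resulting points have size~$O(n^2)$. By~\eqref{eq:count}, only~$O(n^{2D})$ tuples can occur. So two of our elements give the same tuple. Their quotient is an element~$g_n\ne1$ of word length~$O(n)$ that fixes~$A^{n^2}\cdot F$. Then
\[
f_n=A^{-n^2}g_nA^{n^2}
\]
is a nontrivial element of the stabiliser~$G_F$ of~$F$ in~$G$.

Let~$o$ be a point on the axis of~$A$ in the hyperbolic plane, let~$\ell$ be the translation length of~$A$, and set~$z_n=A^{-n^2}o$. Then
\[
\operatorname{dist}(z_n,f_nz_n)=\operatorname{dist}(o,g_no)=O(n).
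\]
Suppose that~$\zeta$ is not in the limit set of~$G_F$. This group is torsion-free, so it acts freely and properly discontinuously on the complement of its limit set in the closed disc. Hence~$\zeta$ has a half-plane neighbourhood~$U$ that is disjoint from all its nontrivial $G_F$-translates. We may take the boundary of~$U$ perpendicular to the axis of~$A$. For large~$n$, the point~$z_n$ lies in~$U$ at distance~$\ell n^2-O(1)$ from this boundary. So~$f_nz_n\in U$, a contradiction. Thus~$\zeta$ is a limit point of~$G_F\subset\Gamma_F$.
\end{proof}

\begin{cor}
\label{cor:lift}
Let~$Y$ be as in Theorem~\ref{thm:limit}, and let~$X\to Y$ be a translation covering branched only over $K$-points. Then the limit set of~$\SL(X)$ contains that of~$\SL(Y)$, and~$\SL(X)$ has trace field~$K$.
\end{cor}

\begin{proof}
Let~$F$ be the set of branch points. The affine automorphisms fixing~$F$ permute the finitely many coverings of~$Y\setminus F$ of a given degree. So a subgroup of finite index lifts to~$X$, and~$\SL(X)$ contains a subgroup of finite index in~$\Gamma_F$. By Theorem~\ref{thm:limit}, this subgroup has the same limit set as~$\SL(Y)$. In particular it contains a hyperbolic element, whose trace generates both trace fields by~(F2).
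\end{proof}

\subsection{Reaching all totally real fields}
The Salem elements we need come from Thurston--Veech's construction.

\begin{lem}
\label{lem:salem}
For every totally real field~$K\subset\R$ other than~$\Q$, there is a translation surface with trace field~$K$ whose horizontal and vertical directions are parabolic and whose Veech group contains a Salem element. For every~$d\ge2$, there is such a surface of genus~$d$ with some trace field of degree~$d$.
\end{lem}

\begin{proof}
We begin with the second statement, and use the staircase surfaces in~$\mathcal H(2d-2)$ from~\cite[\S4.6]{LL}. Their lowest row consists of~$y^2$ squares. Let~$M$ be the intersection matrix of the horizontal and vertical curves. It is proved there, using Hilbert's irreducibility theorem, that the~$d\times d$ matrix~$MM^\top$ has irreducible characteristic polynomial for infinitely many~$y$. Fix such a~$y\ge3$. The largest eigenvalue satisfies~$\mu^2\ge y^2>4$. For the flat structure of Thurston and Veech, the product of the two multitwists has a derivative of trace~$2-\mu^2$.

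We count eigenvalues as in~\cite{LL}. Deleting the lowest row from the intersection graph leaves a path and isolated vertices, whose eigenvalues lie in~$(-2,2)$. By interlacing,~$\mu$ is the only eigenvalue of~$\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$ that is at least~$2$. So all other Galois conjugates of~$\mu^2$ lie in~$(0,4)$, and we have found a Salem element.

Now let~$K$ be given. By Minkowski's theorem, there is a nonzero algebraic integer~$t\in K$ with~$|\sigma(t)|<1$ for every embedding~$\sigma$ other than the inclusion. Then~$|t|>1$, and after taking a power we have~$t>2$. The number~$\lambda>1$ with~$\lambda+\lambda^{-1}=t$ is a Salem number. Pankau proved that every Salem number has a power~$\lambda^k$ that is the stretch factor of a pseudo-Anosov map from Thurston--Veech's construction~\cite[Theorem~A]{Pa}. The number~$\lambda^k+\lambda^{-k}$ lies in~$K$ and exceeds~$2$, while its images under the other embeddings lie in~$(-2,2)$. Hence it generates~$K$. If the flat structure is not a translation structure, we pass to its orientation double cover, to which the affine maps lift.
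\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
An infinitely generated Veech group is nonelementary. If it contains a parabolic element, then it has two parabolic directions, and its trace field is totally real by a theorem of Hubert and Lanneau~\cite{HL}. If this field were~$\Q$, then by~(F2) the surface would be a linear image of a square-tiled surface. Its Veech group would then be a lattice~\cite{GJ}. This proves that the conditions are necessary.

Conversely, let~$Y$ be a surface from Lemma~\ref{lem:salem}, with trace field~$K$. Its Veech group is nonelementary. Rescale the two axes so that the periods span~$K^2$. Choose a zero~$O$ and a vertical saddle connection leaving~$O$ upwards. It starts by crossing a maximal horizontal cylinder~$Z$, whose height~$h$ lies in~$K$. Pick an irrational~$\kappa\in K\cap(0,1)$, and let~$P$ be the point on this saddle connection at distance~$\kappa h$ from~$O$. Then~$P$ is a $K$-point. Let~$X\to Y$ be a double cover branched exactly over~$O$ and~$P$.

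By Corollary~\ref{cor:lift}, the group~$\SL(X)$ has trace field~$K$ and its limit set contains the horizontal direction. The preimage of~$P$ is a zero of~$X$. So the maximal cylinders over~$Z$ have heights~$\kappa h$ and~$(1-\kappa)h$, while their circumferences are commensurable. By~(F1), the horizontal direction is not parabolic on~$X$, and Lemma~\ref{lem:criterion} shows that~$\SL(X)$ is infinitely generated.

The vertical multitwist of~$Y$ fixes~$O$ and~$P$, so a power of it lifts to~$X$ and gives a parabolic element. Finally, if~$Y$ has genus~$d$, then~$X$ has genus~$2d$.
\end{proof}

\subsection{Covers of lattice surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
Normalise~$Y$ so that its periods span~$K^2$. The absolute periods of~$X$ lie in~$K^2$. By~(F2) applied to~$X$, so do its relative periods. Every branch point and every zero of~$Y$ is the image of a zero of~$X$. Hence all branch points are $K$-points, and Corollary~\ref{cor:lift} applies.
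\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:triangle}]
Let~$Y$ be the double regular heptagon, and let~$\nu=2\cos(\pi/7)$. By~\cite{Ve89}, the group~$\SL(Y)$ is conjugate to the Hecke triangle group of signature~$(2,7,\infty)$, which contains
\[
\begin{pmatrix}1&2\nu\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\nu&1\end{pmatrix}.
\]
The trace~$2-2\nu^2\approx-4.49$ is cubic, and its other conjugates are approximately~$-1.11$ and~$1.60$. So this is a Salem element.

Our triangle is the double of the right triangle with angles~$\left(\frac\pi2,\frac{5\pi}{14},\frac\pi7\right)$, which unfolds to~$Y$. Its own unfolding~$X$ is a double cover of~$Y$ branched over the centres of the two heptagons. Each centre is the average of the vertices, so it is a $K$-point. By Corollary~\ref{cor:lift}, the group~$\SL(X)$ has cubic trace field and its limit set is the whole circle.

Inscribe one heptagon in the unit circle with a vertex at the top. Its centre lies in a horizontal cylinder of~$Y$, at distances~$\cos(2\pi/7)$ and~$|\cos(4\pi/7)|$ from the two boundary circles. The ratio of these distances is irrational, since otherwise~$\cos(2\pi/7)$ would satisfy a quadratic equation over~$\Q$. So the maximal cylinders of~$X$ over this cylinder have commensurable circumferences, but their heights are not all commensurable. The horizontal direction is therefore not parabolic on~$X$, and Lemma~\ref{lem:criterion} applies.
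\end{proof}

\end{document}
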